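\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fI}{\mathfrak I}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Murphy's law over $\Z$ without smooth parameters]{Murphy's law over $\Z$ without smooth parameters, for Kodaira fibrations}
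\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every singularity of finite type over $\Z$ is the deformation space of a Kodaira fibration with ample cotangent bundle, and of all its finite \'etale covers. No smooth parameters are added, and the result holds in all characteristics, including mixed characteristic. This answers a question of Vakil for the moduli of surfaces. In particular, every Artinian local algebra over the Witt vectors of $\overline{\F}_p$ is the deformation ring of a surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge 0$. Put $\Lambda=k$ if $p=0$, and let $\Lambda=W(k)$ be the ring of Witt vectors if $p>0$. A deformation of a smooth projective variety $X$ over $k$ is a flat lifting of $X$ to an Artinian local $\Lambda$-algebra with residue field $k$. If $X$ has no vector fields, the functor $\Def_X$ of such liftings is prorepresented by a complete local $\Lambda$-algebra, the \emph{deformation ring} of $X$. For $k=\C$ this is the completed local ring of the Kuranishi space. For $p>0$ it also decides over which rings of mixed characteristic $X$ can be lifted.

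Which rings occur? Vakil \cite{Vak} proved Murphy's law for surfaces with ample canonical bundle: every singularity of finite type over $\Z$ appears on their moduli space, up to smooth parameters. Among the further questions in \cite[Section 2]{Vak}, he asked whether these parameters can be removed. The simplest instance of this is the problem of Morrow and Kodaira \cite[p.~45]{MK}, which asks for a rigid, not infinitesimally rigid manifold. It was solved by Bauer and Pignatelli \cite{BP}. B\"ohning, von Bothmer and Pignatelli \cite{BBP} then found a complex surface with ample canonical bundle and deformation ring $\C[x]/(x^2)$.

We answer Vakil's question for surfaces in its original generality, over $\Z$. The surfaces can be taken from a very restricted class. A \emph{Kodaira fibration} is a smooth, non-isotrivial family $S\to B$ of projective curves of genus $\ge2$ over a smooth projective curve of genus $\ge 2$.

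\begin{theorem}\label{tMain}
Let $Z$ be a scheme of finite type over $\Z$, let $o\in Z(k)$, and let $R$ be the completed local ring of $Z\times\Spec\Lambda$ at $o$. There is a Kodaira fibration $f\colon S\to B$ over $k$ such that
\begin{enumerate}
\item the deformation ring of $S$ is isomorphic to $R$;
\item the same holds for every connected finite \'etale cover of $S$;
\item the Kodaira--Spencer map of $f$ vanishes nowhere, and both $K_S$ and $\Omega^1_S$ are ample.
\end{enumerate}
\end{theorem}

No other rings are possible, so this is a classification.

\begin{corollary}\label{cClass}
The deformation rings of smooth projective surfaces over $k$ with ample canonical bundle and without vector fields are exactly the rings $R$ of Theorem \ref{tMain}.
\end{corollary}

\begin{corollary}\label{cLift}
Let $k=\overline{\F}_p$. Each of the following is the deformation ring of a Kodaira fibration and of all its connected finite \'etale covers:
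\begin{enumerate}
\item any Artinian local $W(k)$-algebra with residue field $k$;
\item the ring of integers of any finite extension of $W(k)[1/p]$.
\end{enumerate}
\end{corollary}

For example, for each $n$ there is an infinitesimally rigid surface with ample cotangent bundle that lifts to $W_n(k)$, while none of its \'etale covers lifts to $W_{n+1}(k)$. There is also a surface that lifts to characteristic $0$ in essentially one way, with any prescribed ramification. Over $\C$, every non-reduced point defined over a number field is the Kuranishi space of an aspherical surface. This surface is \'etale rigid in the sense of \cite{BC}, but not infinitesimally rigid.

The Kodaira fibrations whose deformations have been computed behave very differently. Kodaira's examples \cite{Kod} are unobstructed by Kas \cite{Kas}, and so are the standard Kodaira fibrations of Catanese and Rollenske \cite{CR,Rol}. In characteristic $p$, Szpiro \cite{Szp} used Frobenius pull-backs of Kodaira fibrations to violate the Bogomolov--Miyaoka--Yau inequality. These surfaces do not lift to characteristic $0$, but their Kodaira--Spencer map is identically zero.

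As in \cite{Vak} and \cite{BBP}, we start from a line arrangement. Smooth parameters enter Vakil's argument in two places. The first is Mn\"ev's universality theorem \cite{Mn,LV}, where they keep auxiliary points in general position. Kapovich and Millson \cite{KM} do without them, but allow points and lines to coincide. We specialize the parameters to roots of unity, and then rigidify all of these at once by a single rotation. The second place is the passage to an abelian cover, whose auxiliary branch curves move. We use no auxiliary curves. Instead we treat the lines as sections of a family of curves and branch along them one after the other. The incidences can then be read off from isomorphisms between quotients of a single curve, and these persist in every deformation.

The roadmap is as follows. Section \ref{sFamilies} contains the facts on families of curves that we need, in arbitrary characteristic. In Section \ref{sTowers} we attach a tower of covers to a line arrangement and compare their deformations. In Section \ref{sArrangement} we construct an arrangement whose incidence scheme is given by $R$. Section \ref{sSurface} proves (1) and (2) of Theorem \ref{tMain} and the corollaries. Section \ref{sAmple} treats the cotangent bundle.

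Several ingredients are classical. The covers are those of Kodaira \cite{Kod} and Parshin \cite{Par}, and iterating them is the usual way to produce complete subvarieties of the moduli space of curves, see \cite{GH}. Lemma \ref{lAut} rests on the rigidity theorem of Arakelov \cite{Ara} and Szpiro \cite{Szp}. Lemma \ref{lFibration} uses Horikawa's costability argument \cite{Hor}. Encoding equations by configurations goes back to von Staudt, and Lemma \ref{lRoots} is a variant of results of Mann \cite{Mann} and Boxall \cite{Box}.

\section{Families of curves, their covers and their deformations}\label{sFamilies}

We fix a prime $\ell\ge5$ different from $p$. A \emph{curve} is smooth, projective and connected unless it is given as a subvariety. A \emph{family} $F\to B$ is a smooth projective morphism whose fibres are curves, and $\omega_F$ is its relative canonical bundle. The letter $A$ denotes an Artinian local $\Lambda$-algebra with residue field $k$, and a subscript $A$ indicates a deformation over $A$. In inductions on the length, $A\to A'$ is a surjection with kernel isomorphic to $k$. We put $h_R(A)=\Hom_\Lambda(R,A)$.

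\begin{definition}
Let $F\to B$ be a family and let $D\subset F$ be a disjoint union of sections. An \emph{$\ell$-cover branched along $D$} is a Galois cover $q\colon F'\to F$, with group an $\ell$-group, such that $F'\to B$ is a family, $q$ is \'etale outside $D$, and at each point over $D$ it is \'etale locally given by $v^\ell=y$, where $y$ is an equation of $D$.
\end{definition}

We use two standard facts on tame covers; see \cite{GM}.
\begin{itemize}
\item[(T1)] An $\ell$-cover extends uniquely to every deformation of $(F\to B,D)$. Likewise, a tame cover of curves extends uniquely once its target and its branch points have been deformed.
\item[(T2)] Suppose that the Galois action on $F'$ extends to an action on a deformation $F'_A$ over $B_A$. Then the quotient is a deformation of $F$, and the quotient map is an $\ell$-cover branched along a deformation of $D$. This follows by linearizing the action of the inertia groups.
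\end{itemize}

\begin{lemma}\label{lParshin}
Let $F\to B$ be a family of curves of genus $g\ge2$ over a curve of positive genus, and let $t$ be a section. After a connected finite \'etale base change there is an $\ell$-cover branched along $t$.
\end{lemma}

\begin{proof}
Embed $F$ into its relative Jacobian $J$ by means of $t$. After an \'etale base change $J[\ell]$ is constant. Pulling back multiplication by $\ell$ gives an \'etale Galois cover $F^1\to F$ with group $J[\ell]$ and connected fibres over $B$. The preimage $T$ of $t$ consists of $\ell^{2g}$ disjoint sections.

The $\ell$-th roots of $\OO(T)$ in the relative Picard scheme form a finite \'etale cover of $B$. So after another \'etale base change, $\OO(T)$ is an $\ell$-th power up to a line bundle from $B$. After an \'etale base change of degree $\ell$, that line bundle is an $\ell$-th power too. We obtain a cyclic cover $F^2\to F^1$ of degree $\ell$ branched along $T$.

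Let $F'$ be the Galois closure of $F^2\to F$. It is the normalized compositum of the conjugates of $F^2$ under $J[\ell]$. Hence its group is an $\ell$-group and it has the required local form. In particular $F'$ is smooth over $B$. Its Stein factorization is \'etale over $B$, and we take it as the new base.
\end{proof}

\begin{lemma}\label{lFranchis}
Let $s\colon B\to C$ be a finite separable map of curves.
\begin{enumerate}
\item If $M$ is a line bundle of negative degree on $C$, then $H^1(C,M)\to H^1(B,s^*M)$ is injective.
\item Suppose $g(C)\ge2$. If $s_A\colon B_A\to C_A$ and $s'_A\colon B_A\to C'_A$ are deformations of $s$ with the same source, then there is a unique isomorphism of deformations $C_A\to C'_A$ taking $s_A$ to $s'_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Q=s_*\OO_B/\OO_C$ and let $h\colon\tilde B\to C$ be the Galois closure of $s$. Evaluation along the $\deg s$ maps $\tilde B\to B$ over $C$ embeds $h^*s_*\OO_B$ into a trivial bundle, and sends $1$ to a constant vector. It therefore embeds the vector bundle $h^*Q$ into a trivial bundle. So $H^0(M\otimes Q)=0$, which gives the claim.

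(2) By induction we may identify the two deformations over $A'$. Then $C_A$ and $C'_A$ differ by a class $\xi\in H^1(T_C)$. The obstructions to extending $s_{A'}$ to maps $B_A\to C_A$ and $B_A\to C'_A$ differ by $s^*\xi$, and both vanish. By (1), $\xi=0$. The two maps now differ by an element of $H^0(s^*T_C)=0$. The isomorphism is unique because $H^0(T_C)=0$.
\end{proof}

Suppose $p>0$, and let $M$ be a line bundle on a smooth variety $X$. The cokernel of the Frobenius map $\OO_X\to \mathrm{Fr}_*\OO_X$ embeds into $\mathrm{Fr}_*\Omega^1_X$. Hence
\begin{equation}\label{fFrob}
H^0(\Omega^1_X\otimes M^p)=0\quad\Longrightarrow\quad \mathrm{Fr}^*\colon H^1(M)\to H^1(M^p)\text{ is injective.}
\end{equation}

\begin{lemma}\label{lAut}
Let $F\to B$ be a family over a curve, with $\omega_F$ ample. Then every automorphism of $F$ over $B$ extends uniquely to every deformation $F_A\to B_A$.
\end{lemma}

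\begin{proof}
We claim that $H^1(F,\omega_F^{-1})=0$. For $p=0$ this is Kodaira vanishing. Let $p>0$ and $m\ge1$. On each fibre, $\Omega^1_F\otimes\omega_F^{-pm}$ is an extension of line bundles of negative degree, so it has no sections. By \eqref{fFrob}, $H^1(\omega_F^{-1})$ injects into $H^1(\omega_F^{-p^e})$ for all $e$. The latter vanishes for $e\gg0$ by Serre duality and Serre vanishing.

Since also $H^0(\omega_F^{-1})=0$, any two deformations of $F$ over the same $B_A$ are uniquely isomorphic. Apply this to $F_A$ and to the deformation obtained by composing the identification of its closed fibre with the given automorphism.
\end{proof}

\begin{lemma}\label{lFibration}
Let $f\colon S\to B$ be a family over a curve of genus $\ge2$. Suppose that there is a nef divisor $N$ on $S$ with $(\omega_S-f^*K_B)\cdot N<0$. Then every deformation $S_A$ carries a unique deformation $f_A\colon S_A\to B_A$ of $f$.
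\end{lemma}

\begin{proof}
Put $E=R^1f_*\OO_S$. We first show that $\Hom(K_B,E)=0$. For $p=0$ this holds because $E^\vee=f_*\omega_S$ is nef \cite{Fuj}.

Let $p>0$, and let $S\to S^{(p)}$ be the Frobenius relative to $B$. The cokernel of $\OO_{S^{(p)}}\to\OO_S$ embeds into $\omega_S$. Pushing forward to $B$, we see that the kernel of the induced map $\mathrm{Fr}_B^*E\to E$ is a subsheaf of $f_*\omega_S$. The hypothesis on $N$ gives $\Hom(K_B^m,f_*\omega_S)=0$ for all $m\ge1$. So a nonzero map $K_B^m\to E$ yields a nonzero map $K_B^{pm}\to\mathrm{Fr}_B^*E\to E$. As there are no such maps for $m\gg0$, there is none for $m=1$.

By the Leray sequence, $H^1(B,T_B)\to H^1(S,f^*T_B)$ is therefore surjective. Suppose that $f_{A'}$ has been constructed, and choose any lifting $B_A$ of $B_{A'}$. The obstruction to extending $f_{A'}$ lies in $H^1(S,f^*T_B)$, so we can kill it by changing $B_A$. Uniqueness holds because necessarily $\OO_{B_A}=f_*\OO_{S_A}$.
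\end{proof}

\begin{lemma}\label{lGeneric}
Let $f\colon S\to B$ be a family of curves of genus $\ge2$ over a curve, with nowhere vanishing Kodaira--Spencer map. Then $H^0(T_S)=0$, and a first order deformation of $S$ that is trivial over a dense open subset of $B$ is trivial.
\end{lemma}

\begin{proof}
On every fibre $S_b$ the extension $0\to T_{S_b}\to T_S|_{S_b}\to\OO\to0$ does not split, so $H^0(T_S|_{S_b})=0$. Hence $f_*T_S=0$, the sheaf $R^1f_*T_S$ is locally free, and $H^1(S,T_S)=H^0(B,R^1f_*T_S)$.
\end{proof}

\begin{lemma}\label{lRetract}
Let $h_R\to h_{R'}\to h_R$ be maps of prorepresentable functors whose composite is the identity. If the second map is injective on $k[\varepsilon]$-points, then both maps are isomorphisms.
\end{lemma}

\begin{proof}
The map $R\to R'$ has a left inverse. It is surjective on relative cotangent spaces, hence surjective.
\end{proof}

\section{Properties of towers from line arrangements}\label{sTowers}

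In the next definition $O$ is a local $\Lambda$-algebra with residue field $k$. A subset of $O$ is \emph{separated} if its elements have pairwise distinct residues. An \emph{affine map} is a map $z\mapsto az+b$ whose \emph{slope} $a$ is a unit.

\begin{definition}
A \emph{line arrangement} over $O$ consists of a finite separated set $\Delta\subset O$ with $|\Delta|\ge2$, and a finite set $\fL$ of affine maps, containing the identity, whose slopes have pairwise distinct residues. Its lines are the horizontal lines $w=\delta$, for $\delta\in\Delta$, and the graphs $w=L(z)$, for $L\in\fL$. It is \emph{equisingular} if the $z$-coordinates of the intersection points of its lines form a separated set.
\end{definition}

\begin{definition}
Let $(\Delta,\fL)$ be an arrangement over $k$. A \emph{link} is a triple $(L,L',\sigma)$, where $L,L'\in\fL$ and $\sigma\subset\Delta$ has at least two elements, such that $\varphi=L'L^{-1}$ maps $\sigma$ into $\Delta$. We fix a set of links that connects every $L\in\fL$ to the identity.

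The \emph{incidence functor} $\fI$ assigns to $A$ the set of liftings $\delta_A$, $L_A$ of all $\delta\in\Delta$ and $L\in\fL$ such that $\id_A=\id$ and
\[
L'_AL_A^{-1}(\delta_A)=\varphi(\delta)_A\qquad\text{for all chosen links }(L,L',\sigma)\text{ and all }\delta\in\sigma .
\]
Liftings are taken up to an affine change of coordinate that reduces to the identity, applied simultaneously to $z$ and $w$.
\end{definition}

The goal of this section is the following result.

\begin{theorem}\label{tTower}
Suppose that $\fI$ is prorepresented by $R$ and that the universal arrangement over $R$ is equisingular. Then there is a Kodaira fibration $S\to B$ with deformation ring $R$, nowhere vanishing Kodaira--Spencer map, and $\omega_S$ ample.
\end{theorem}

We need some vocabulary for families with sections that may meet.

\begin{definition}
Let $F\to B$ be a family over a curve, with a finite set of distinct sections.
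\begin{enumerate}
\item The set is \emph{ordinary} if, at each point of $F$, all pairs of sections through that point have the same intersection multiplicity there, and this is a power of $\ell$ (possibly $1$).
\item It is \emph{immersed} if no nonzero tangent vector of $B$ induces a trivial first order deformation of the fibre with its marked points.
\item An \emph{equisingular deformation} is a deformation of $F\to B$ and of the sections, together with a section $b_A$ of $B_A$ through each point $b$ over which two sections meet. We require that, near $b$, the divisor on $B_A$ where any two sections agree is a multiple of $b_A$.
\end{enumerate}
\end{definition}

Each of these properties is preserved by \'etale base change.

\begin{lemma}\label{lLifting}
Let $q\colon F'\to F$ be an $\ell$-cover of families over a curve $B$, branched along $D$. Let $t_1,\dots,t_m$ be sections of $F$ which, together with the components of $D$, form an ordinary set. Let $B'$ be the normalization of an irreducible component of the fibre product over $B$ of the covers $t_j^*F'\to B$. Consider all lifts of all the $t_j$ to sections of $F'\times_BB'$.
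\begin{enumerate}
\item These lifts form an ordinary set.
\item The cover $B'\to B$ is tame. If it is ramified at $b'$, then for some $j$ all lifts of $t_j$ meet the ramification divisor of $q$ transversally over $b'$.
\item Every equisingular deformation of $(F\to B;D,t_1,\dots,t_m)$ induces, functorially in $A$, a deformation of $q$ and of $B'\to B$, and an equisingular deformation of the lifts.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a local parameter at $b\in B$. If $t_j$ meets $D$ over $b$ with multiplicity $a$, then $t_j^*F'$ is locally given by $v^\ell=eu^a$ with $e$ a unit. Here $a$ is a power of $\ell$. So $B'\to B$ is \'etale over $b$ unless $a=1$ for some $j$, and in that case it has ramification index $\ell$ at all points over $b$.

Let $u'$ be a local parameter at a point $b'$ over $b$, and let $P\in D$ lie over $b$. In both cases the sections $t_j$ through $P$ have the form
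\[
y=e_j\,u'^{\,\ell c}.
\]
Since the set is ordinary, $c$ is a power of $\ell$ independent of $j$, and the units $e_j$ have distinct values at $b'$. The lifts through a given point over $P$ are
\begin{equation}\label{fLifts}
v=e_j^{1/\ell}\,u'^{\,c},
\end{equation}
where all $\ell$ roots occur. Their leading coefficients are pairwise distinct, so any two of them meet with multiplicity $c$. At a point where $q$ is \'etale, distinct lifts come from distinct sections $t_i,t_j$, and they meet with the same multiplicity as the pull-backs of $t_i,t_j$ to $B'$. This proves (1). If $a=1$ then $c=1$, which proves (2).

For (3), extend $q$ by (T1). Extend $B'\to B$ by (T1), branched along the sections $b_A$. The reduced preimages $b'_A$ are then sections; let $u'$ be an equation of $b'_A$. Where $t_j$ avoids $D$, its lifts extend uniquely because $q$ is \'etale there. Near $b'$, equisingularity gives $y=e_ju'^{\,\ell c}$ over $A$, with $e_j$ a unit. So the lifts extend across $b'$ by formula \eqref{fLifts}. The difference of two such lifts is a unit times $u'^{\,c}$. At points where $q$ is \'etale, the divisors of agreement are pulled back from $B_A$. Hence the deformation is equisingular.
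\end{proof}

\begin{construction}\label{cTower}
Let $\pi\colon C\to\P^1$ be the Kummer cover with function field
\[
k\bigl(w,\ (w-\delta)^{1/\ell}:\delta\in\Delta\bigr),
\]
and let $G$ be its group. It is branched over $\Delta\cup\{\infty\}$ with index $\ell$. For $\sigma\subset\Delta$ with $|\sigma|\ge2$, let $p_\sigma\colon C\to C_\sigma$ be the quotient obtained by using only the $\delta\in\sigma$. Each $C_\sigma$ dominates the Fermat curve of degree $\ell$, so it has genus $\ge2$.

Consider $\P^1\times\P^1$ as a family over the $z$-line. Let $D$ consist of the horizontal lines over $\Delta\cup\{\infty\}$, and take the graphs of the $L\in\fL$ as further sections. As the slopes are distinct and nonzero, all intersections are transversal, also at $(\infty,\infty)$. By the hypothesis of Theorem \ref{tTower}, every homomorphism $R\to A$ gives an equisingular deformation.

Apply Lemma \ref{lLifting} to $\pi\times\id$. We get a cover $z\colon B_0\to\P^1$. We keep \emph{all} lifts of the identity and \emph{one} lift of every other $L$. This gives distinct maps
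\[
s_1,\dots,s_n\colon B_0\to C,\qquad \pi\circ s_j=L_j\circ z,\qquad L_1=\id,
\]
which we regard as sections of $F_0=C\times B_0$. By Lemma \ref{lLifting}(2), at every point of $B_0$ some $ds_j$ is nonzero. So this set of sections is ordinary and immersed.

Suppose that $F_{j-1}\to B_{j-1}$ has been constructed, with an ordinary and immersed set of sections $t_j,\dots,t_n$ lying over $s_j,\dots,s_n$. After an \'etale base change, Lemma \ref{lParshin} gives an $\ell$-cover branched along $t_j$. Apply Lemma \ref{lLifting} to it, and keep one lift of each of $t_{j+1},\dots,t_n$. We obtain $F_j\to B_j$ with an ordinary set of sections.

This set is again immersed. Suppose that a nonzero tangent vector $\tau$ at $b'\in B_j$ induces a trivial deformation of the marked fibre. The fibre has no vector fields, so the Galois action and its fixed points are constant in this trivialization. Passing to the quotient, the deformation of the fibre of $F_{j-1}$ marked by $t_j,\dots,t_n$ is trivial. So $\tau$ maps to zero in $B_{j-1}$, and $B_j\to B_{j-1}$ is ramified at $b'$. By Lemma \ref{lLifting}(2), one of our sections meets the ramification divisor transversally over $b'$. This contradicts the fact that both are constant along $\tau$.

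Put $B=B_n$ and pull everything back to $B$, keeping the notation. We obtain the \emph{tower}
\[
S=F_n\xrightarrow{q_n}F_{n-1}\to\dots\to F_1\xrightarrow{q_1}F_0=C\times B,
\]
in which $q_j$ is an $\ell$-cover branched along a section $t_j$ of $F_{j-1}$ lying over $s_j\colon B\to C$. All $s_j$ are separable. No sections remain on $S$, so being immersed means that the Kodaira--Spencer map of $f\colon S\to B$ vanishes nowhere. By Lemma \ref{lLifting}(3), the whole tower deforms over $R$, which defines
\[
\iota\colon h_R\to\Def_S .
\]
\end{construction}

\begin{proposition}\label{pPositive}
The bundles $\omega_{F_j}$ are ample for $j\ge1$, and $f\colon S\to B$ satisfies the hypothesis of Lemma \ref{lFibration}.
\end{proposition}

\begin{proof}
Put $c=1-1/\ell$ and $\omega=\omega_{F_{j-1}}$. Then $\omega_{F_j}$ is numerically the pull-back of $M=\omega+ct_j$. For $j>1$ we may assume by induction that $\omega$ is ample. For $j=1$ it is nef, and vanishes only on the curves $\{x\}\times B$, which meet $t_1$ and are different from it. In both cases $\omega\cdot t_j>0$. Adjunction gives $t_j^2=-\omega\cdot t_j$, so $M\cdot t_j=\omega\cdot t_j/\ell>0$. On every other irreducible curve $M$ is positive as well, and $M^2=M\cdot\omega+cM\cdot t_j>0$. By the Nakai--Moishezon criterion, $M$ is ample.

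Let $N$ be a fibre of the projection $S\to C$. Let $m_j\ge\ell^j$ be the degree of $F_j\to F_0$, and let $e=\deg z/|G|$ be the common degree of the $s_j$. Numerically, $\omega_S$ is the pull-back of $K_C$ plus $c$ times the sum of the pull-backs of the $t_j$. Therefore
\[
\omega_S\cdot N=c\sum_{j=1}^n\frac{m_n}{m_{j-1}}\,e<m_ne\le m_n\deg K_B=f^*K_B\cdot N. \qedhere
\]
\end{proof}

\begin{proposition}\label{pDescent}
There is a natural transformation $\Phi\colon\Def_S\to\fI=h_R$ with $\Phi\circ\iota=\id$, and $\Phi$ is injective on $k[\varepsilon]$-points.
\end{proposition}

\begin{proof}
Let $S_A$ be a deformation of $S$.

\medskip
\textbf{Step 1: The tower deforms.} By Lemma \ref{lFibration} we get $S_A\to B_A$. By Lemma \ref{lAut}, the Galois action of $q_n$ extends to $S_A$. By (T2), the quotient is a deformation $F_{n-1,A}$ with a branch section $t_{n,A}$. Repeating this, we get deformations of all $F_j$, $q_j$ and $t_j$.

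The family $F_{0,A}$ is of the form $C_A\times_AB_A$. Indeed, suppose this is known over $A'$. The liftings of $C_{A'}\times B_{A'}$ to a family over $B_A$ form a torsor under $H^1(C\times B,\mathrm{pr}^*T_C)$. By the K\"unneth formula this space equals $H^1(C,T_C)$, so all liftings come from liftings of $C_{A'}$. Projecting the sections $t_{j,A}$ gives maps $s_{j,A}\colon B_A\to C_A$.

\medskip
\textbf{Step 2: The Kummer cover deforms.} For $g\in G$, the map $g\circ s_1$ is one of the $s_j$. By Lemma \ref{lFranchis}(2), $g$ extends to an automorphism $g_A$ of $C_A$ with $s_{j,A}=g_A\circ s_{1,A}$. Extensions of automorphisms are unique, so $G$ acts on $C_A$. By (T2), the quotient map is an $\ell$-cover $\pi_A\colon C_A\to\P^1_A$. Choose a coordinate lifting $w$ in which the branch section through $\infty$ is constant. The other branch sections are liftings $\delta_A$ of the $\delta\in\Delta$. Put $z_A=\pi_A\circ s_{1,A}$.

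\medskip
\textbf{Step 3: The links persist.} Consider a link $(L_i,L_j,\sigma)$, and put $\varphi=L_jL_i^{-1}$ and $\sigma'=\varphi(\sigma)$. The map $\varphi$ lifts to an isomorphism $\theta\colon C_\sigma\to C_{\sigma'}$. Both $\theta p_\sigma s_i$ and $p_{\sigma'}s_j$ lift $L_j\circ z$ through the Galois cover $C_{\sigma'}\to\P^1$. So we can choose $\theta$ such that they are equal.

By Lemma \ref{lFranchis}(2), $\theta$ extends to an isomorphism $\theta_A$ between the corresponding quotients of $C_A$, compatible with $s_{i,A}$ and $s_{j,A}$. By uniqueness of extensions, $\theta_A$ conjugates one Galois group into the other. So it descends to an automorphism $\varphi_A$ of $\P^1_A$ that respects the branch sections. Thus $\varphi_A$ is affine, $\varphi_A(\delta_A)=\varphi(\delta)_A$ for $\delta\in\sigma$, and
\[
\pi_A\circ s_{j,A}=\varphi_A\circ\pi_A\circ s_{i,A}.
\]
The links connect every line to the identity. Hence $\pi_A\circ s_{j,A}=L_{j,A}\circ z_A$ for a unique affine lifting $L_{j,A}$ of $L_j$, and $\varphi_A=L_{j,A}L_{i,A}^{-1}$ for each link. This is an element $\Phi(S_A)$ of $\fI(A)$.

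All the extensions above are unique. So if $S_A$ comes from $\iota$, we recover the tower that was used to construct it. Therefore $\Phi\circ\iota=\id$.

\medskip
\textbf{Step 4: Injectivity.} Let $A=k[\varepsilon]$, and suppose that $\Phi(S_A)$ is trivial. In a suitable coordinate, all $\delta_A$ and $L_{j,A}$ are constant. By (T1), $\pi_A$ is constant too.

Let $U\subset B$ be the dense open set on which $z$ is \'etale and the $s_j$ take pairwise distinct values, none of which is a ramification point of $\pi$. Over $U$, the map $F_{j-1}\to\P^1\times B$ is \'etale along $t_j$. Since $z$ is \'etale on $U$, there is a trivialization of $U_A$ in which $z_A$ is constant.

We show by induction that $F_{j,A}$ is trivial over $U_A$, compatibly with its map to $\P^1\times U_A$. This holds for $j=0$. Suppose it holds for $j-1$. Then $t_{j,A}$ lifts the constant section $L_j\circ z$ through a map that is \'etale along $t_j$, so $t_{j,A}$ is constant. By (T1), $F_{j,A}$ is trivial over $U_A$.

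Thus $S_A$ is trivial over $U$, and Lemma \ref{lGeneric} shows that it is trivial. As $\Phi$ is linear on tangent spaces, it is injective on them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tTower}]
The functor $\Def_S$ is prorepresentable, because $H^0(T_S)=0$ by Lemma \ref{lGeneric}. By Proposition \ref{pDescent} and Lemma \ref{lRetract}, $\iota$ is an isomorphism. The other assertions were shown in Construction \ref{cTower} and Proposition \ref{pPositive}.
\end{proof}

\section{A line arrangement with prescribed incidence scheme}\label{sArrangement}

Let $Z$, $o$ and $R$ be as in Theorem \ref{tMain}, so that $h_R(A)$ is the set of liftings of $o$ to $Z(A)$. In this section we prove:

\begin{theorem}\label{tArrangement}
There is a line arrangement over $k$, with a set of links, whose incidence functor is prorepresented by $R$ and whose universal arrangement is equisingular.
\end{theorem}

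We first encode $R$ by similar triangles.

\begin{lemma}\label{lEquations}
There is a finite system of equations of the forms $uv=w$ and $u+v=w$, and a solution in $k$ with all entries different from $0$ and $1$, whose functor of liftings is $h_R$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is affine. After introducing unknowns for intermediate results, $Z$ is defined by equations of the forms $\xi_i=1$, $\xi_i+\xi_j=\xi_h$ and $\xi_i\xi_j=\xi_h$.

Let $a\in k$ be a root of unity of order $M\ge3$. We treat $a,a^2,\dots,a^{M-1}$ as unknowns, subject to $a\cdot a^i=a^{i+1}$ for $1\le i\le M-2$ and to $a^2\cdot a^{M-1}=a$. As $M$ is invertible in $k$, this solution has a unique lifting to every $A$. We do the same with two more roots of unity $b$ and $c$.

Replace each $\xi_i$ by three unknowns $\xi_i+a$, $\xi_i+b$, $\xi_i+c$, subject to
\[
(\xi_i+a)+b=(\xi_i+b)+a,\qquad(\xi_i+a)+c=(\xi_i+c)+a .
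\]
The three types of equations for $Z$ are equivalent to
\begin{gather*}
a(\xi_i+b)=a+ab,\\
(\xi_i+a)+(\xi_j+b)=(\xi_h+a)+b,\\
\bigl(c+(\xi_i+a)(\xi_j+b)\bigr)+ab=\bigl((\xi_h+c)+a(\xi_j+b)\bigr)+b(\xi_i+a).
\end{gather*}
Introduce an unknown for every sum and product displayed, using the same unknown for the two sides of an equation. At the point $o$, each of these quantities is a nonconstant polynomial in $a,b,c$. There are infinitely many roots of unity in $k$, so we can choose $a,b,c$ such that none of the values is $0$ or $1$.
\end{proof}

We identify the unknowns with their values in $R$. A \emph{figure} is a finite separated subset of $R$ containing $0$ and $1$. A \emph{requirement} states that an ordered triple in one figure is \emph{similar} to an ordered triple in another, that is, mapped to it by an affine map. We make a list of figures as follows. Different entries of the list count as different figures, even if they are equal as sets.
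\begin{itemize}
\item For each unknown $u$ take the triangle $\{0,1,u\}$.
\item For each equation $uv=w$ take the figure $\{0,1,u,w\}$. Require that $(0,u,w)$ is similar to the triangle $(0,1,v)$.
\item For each equation $u+v=w$ take the figures $\{0,1,u,w\}$ and $\{0,1,v,w\}$. Require that $(0,w,u)$ in the first is similar to $(w,0,v)$ in the second.
\item Whenever an unknown $u$ occurs in one of these four-point figures, require that the triple $(0,1,u)$ is similar to the triangle of $u$.
\end{itemize}
These sets are separated, because no unknown has residue $0$ or $1$. Finally, replace each requirement by a chain of three requirements passing through two new triangles of the same shape. We obtain figures $Q_v$ and requirements $\alpha$ with the following properties.
\begin{itemize}
\item[(F1)] The liftings to $A$ of the residues of all figures, fixing $0$ and $1$ and satisfying all requirements, are classified by $h_R(A)$.
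\item[(F2)] Each requirement joins two different figures, one of which consists only of the triple concerned. No two requirements join the same pair of figures.
\end{itemize}

Let $\Gamma\subset k^*$ be the group of roots of unity of $\ell$-power order. We regard $\Gamma$ also as a subset of $\Lambda$ and of $R$, by means of the unique lifts. A statement holds for \emph{general} $t\in\Gamma^d$ if it holds outside a proper Zariski closed subset of $(k^*)^d$. Such $t$ exist, since $\Gamma$ is infinite. A \emph{monomial} is a Laurent monomial with a coefficient in $k^*$.

\begin{lemma}\label{lRoots}
Let $P(t,\gamma)$ be a Laurent polynomial over $k$ in $d+s$ variables. For general $t\in\Gamma^d$, every zero $(t,\gamma)\in\Gamma^{d+s}$ of $P$ is a specialization of a \emph{monomial solution}. This means an identity
\[
P(T_1^n,\dots,T_d^n,m_1,\dots,m_s)=0,
\]
where $n\ge1$ and the $m_j$ are monomials in $T_1,\dots,T_d$.
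\end{lemma}

\begin{proof}
Let $k_0\subset k$ be the field generated by the coefficients of $P$ and the $\ell$-th roots of unity. It is finitely generated, so $\Gamma_0=\Gamma\cap k_0$ is finite. A generator $\eta$ of $\Gamma_0$ is not an $\ell$-th power in $k_0$. As $\ell$ is odd, $X^{\ell^e}-\eta$ is irreducible over $k_0$ for all $e$. Hence elements of $\Gamma$ in distinct cosets of $\Gamma_0$ are linearly independent over $k_0$.

Given a zero $(t,\gamma)$, call two exponents $\nu,\nu'\in\Z^{d+s}$ of $P$ equivalent if $(t,\gamma)^{\nu-\nu'}\in\Gamma_0$. By linear independence, the terms in each equivalence class add up to zero. Let $H\subset\Z^{d+s}$ be generated by the differences of equivalent exponents. There are finitely many possibilities for $H$. For each possibility with $H\cap\Z^d\ne0$, fix a nonzero $\nu$ in this intersection, and exclude the $t$ with $t^\nu\in\Gamma_0$.

For the remaining $t$ we have $H\cap\Z^d=0$. So there is a homomorphism $\chi\colon\Z^{d+s}\to\Z^d$ that kills $H$ and is multiplication by some $n\ge1$ on $\Z^d$. Multiply the $i$-th coordinate of $(t,\gamma)$ by $T^{\chi(e_i)}$. All terms in a class are then multiplied by the same monomial, so $P$ vanishes identically. Rescaling $T_i$ by an $n$-th root of $t_i$ gives the stated form.
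\end{proof}

We now place all figures on one line. Choose $x_v,y_v\in\Gamma$ and put
\[
d_v=y_v-x_v,\qquad g_v(q)=x_v+d_vq,\qquad
\Delta_0=\{g_v(q): q\in Q_v\setminus\{0,1\},\ \text{all }v\},\qquad\Delta_\infty=\Gamma\cup\Delta_0 .
\]
If the requirement $\alpha$ is given by an affine map $h_\alpha$ from a triple in $Q_v$ to a triple in $Q_w$, put $\varphi_\alpha=g_wh_\alpha g_v^{-1}$. Let $\sigma_\alpha$ be the image of the first triple under $g_v$, and let $a_\alpha\in k^*$ be the residue of the slope of $\varphi_\alpha$.

\begin{proposition}\label{pPlace}
For general $x_v,y_v$ the following hold.
\begin{enumerate}
\item The elements $g_v(q)$, for all $v$ and $q\in Q_v$, have nonzero and pairwise distinct residues. Those in $\Delta_0$ have residues outside $\Gamma$.
\item $a_\alpha\ne1$, and $a_\alpha\ne a_\beta^{\pm1}$ for $\alpha\ne\beta$.
\item If $\delta,\delta'\in\Delta_\infty$, and $\varphi_\alpha(\delta)$ and $\delta'$ have the same residue, then $\delta\in\sigma_\alpha$.
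\end{enumerate}
\end{proposition}

\begin{proof}
We work over $k$. In a monomial solution we write $x_v=X_v^n$ and $y_v=Y_v^n$. The last assertion of (1) follows from Lemma \ref{lRoots}, since $(1-q)X^n+qY^n$ is not a monomial for $q\ne0,1$. The rest of (1) excludes finitely many nontrivial polynomial relations. So does (2), by (F2) and because $a_\alpha$ is a constant multiple of $d_w/d_v$.

For (3), write $h_\alpha(q)=aq+b$. The equation $\varphi_\alpha(\delta)=\delta'$ reads
\[
d_v(\delta'-x_w)=d_w\bigl(a(\delta-x_v)+bd_v\bigr).
\]
Each of $\delta,\delta'$ is either an unknown element of $\Gamma$ or one of the finitely many $g_u(q)$. By Lemma \ref{lRoots} it suffices to consider identities in which each of them is a monomial or some $g_u(q)$.

Setting $Y_v=X_v$ shows that $\delta$ restricts to $X_v^n$ on this divisor. So $\delta$ is either $g_v(q)$ with $q\in Q_v$, or $X_v^{n-r}Y_v^r$ with $r\in\Z$. In both cases $g_v^{-1}(\delta)$ is a function of $Y_v/X_v$ alone. In the same way, $g_w^{-1}(\delta')$ is a function of $Y_w/X_w$ alone. These two functions correspond under $h_\alpha$, and $v\ne w$, so both are constant. But $(T^r-1)/(T^n-1)$ is constant only for $r=0$ and $r=n$.

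Hence $\delta=g_v(q)$ and $\delta'=g_w(q')$ with $q\in Q_v$, $q'\in Q_w$ and $h_\alpha(q)=q'$ over $k$. By (F2), one of the two figures is just the triple. So $q$ belongs to the first triple.
\end{proof}

Fix such $x_v,y_v$. Then $\Delta_\infty$ is separated, and $\varphi_\alpha$ has a unique fixed point $z_\alpha\in R$. The set
\[
E_\alpha=\Delta_\infty\cup\varphi_\alpha^{-1}(\Delta_\infty)\cup\{z_\alpha\}
\]
is separated too. For the first two parts this is (3), together with $\varphi_\alpha(\sigma_\alpha)\subset\Delta_\infty$. If $z_\alpha$ had the residue of an element of either part, it would have the residue of some $\delta\in\Delta_\infty$. By (3) we would have $\delta\in\sigma_\alpha$. This is impossible, since $\sigma_\alpha$ and $\varphi_\alpha(\sigma_\alpha)$ have disjoint residues by (1).

Choose distinct $\eta_0,\eta_1\in\Gamma$, different from the residues of all $\varphi_\alpha^{-1}(0)$. Take new parameters $x_\alpha,y_\alpha,\zeta\in\Gamma$, and put $d_\alpha=y_\alpha-x_\alpha$. Let $L_\alpha$ be the affine map with $x_\alpha\mapsto\eta_0$ and $y_\alpha\mapsto\eta_1$. We define
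\[
\rho(z)=\zeta z,\qquad\fL=\{\id,\rho\}\cup\bigcup_\alpha\{L_\alpha,\varphi_\alpha L_\alpha\}.
\]
We call $\{\id,\rho\}$ the pair $0$, and $\{L_\alpha,\varphi_\alpha L_\alpha\}$ the pair $\alpha$. For general parameters the slopes have distinct residues.

\begin{proposition}\label{pSeparated}
For general $x_\alpha,y_\alpha,\zeta$, the $z$-coordinates of the intersection points of the graphs of the $L\in\fL$, with each other and with the lines $w=\delta$ for $\delta\in\Delta_\infty$, form a separated set.
\end{proposition}

\begin{proof}
The intersections of the lines of one pair, with each other and with the horizontal lines, have their $z$-coordinates in
\[
\Xi_0=\Delta_\infty\cup\zeta^{-1}\Delta_\infty\cup\{0\},\qquad\text{respectively}\qquad\Xi_\alpha=L_\alpha^{-1}(E_\alpha).
\]
Each $\Xi_\alpha$ is separated. So is $\Xi_0$ for general $\zeta$, by Proposition \ref{pPlace}(1). We call the remaining intersection points \emph{mixed}.

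From now on we compute with residues. The elements of $\Xi_0$ have the form $c\gamma'$, where $\gamma'\in\Gamma$ and $c$ belongs to a fixed finite subset of $k$. The elements of $\Xi_\alpha$ have the form
\[
x_\alpha+d_\alpha s,\qquad s=a\gamma+b,\quad\gamma\in\Gamma,
\]
where $(a,b)$ belongs to a fixed finite set. Here either $a=0$, or $b\ne0,1$; the latter holds by the choice of $\eta_0$ and $\eta_1$. By Lemma \ref{lRoots}, it suffices to examine the monomial solutions of the possible coincidences.

\medskip
\textbf{Step 1: $\Xi_\alpha$ and $\Xi_\beta$ for $\alpha\ne\beta$.} There is no identity $x_\alpha+d_\alpha s=x_\beta+d_\beta s'$. Indeed, setting $Y_\alpha=X_\alpha$ and $Y_\beta=X_\beta$ would give $X_\alpha^n=X_\beta^n$.

\medskip
\textbf{Step 2: $\Xi_\alpha$ and $\Xi_0$.} Dropping the index $\alpha$, consider an identity
\[
(1-b)x+by+a\gamma y-a\gamma x=c\gamma' .
\]
Suppose that $s$ is not constant. Then $\gamma$ is not constant and the four terms on the left are nonzero. The only pairs of terms that can be proportional are $(x,\gamma y)$ and $(y,\gamma x)$, and these cannot both be. So at least two terms survive, which is impossible.

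Thus $s$ is constant, and $(1-s)x+sy$ has at most one term. So $s$ is $0$ or $1$, and the common residue is $x_\alpha$ or $y_\alpha$. These two elements of $R$ belong to both of the separated sets $\Xi_\alpha$ and $\Xi_0$. Hence the coincidence already holds in $R$.

\medskip
\textbf{Step 3: Mixed points.} A line of the pair $\alpha$ has the form $w=\lambda(z-x_\alpha)/d_\alpha+\mu$, where $\lambda$ and $\mu$ are constants and $\lambda$ is $\eta_1-\eta_0$ or $a_\alpha(\eta_1-\eta_0)$. Its intersections with a line $w=mz$, $m\in\{1,\zeta\}$, and with a line of the pair $\beta$ with constants $\lambda',\mu'$, have $z$-coordinates
\[
\frac{\lambda x_\alpha-\mu d_\alpha}{\lambda-md_\alpha},\qquad
\frac{\lambda x_\alpha d_\beta-\lambda'x_\beta d_\alpha+(\mu'-\mu)d_\alpha d_\beta}{\lambda d_\beta-\lambda'd_\alpha}.
\]
The denominators are irreducible polynomials in the parameters and are not monomials. They do not divide the numerators, as one sees from the coefficient of $x_\alpha$ in the coordinates $x_\alpha,d_\alpha,x_\beta,d_\beta$. By Proposition \ref{pPlace}(2), the denominators of different mixed points are not proportional.

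So these rational functions are pairwise distinct, and they have distinct values for general parameters. Each of them has a pole on the torus, which persists when the parameters are replaced by $n$-th powers. In a monomial solution, an element of $\Xi_0$ or of any $\Xi_\beta$ becomes a Laurent polynomial. So it cannot agree with a mixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tArrangement}]
For general fixed $x_\alpha,y_\alpha$, only finitely many $\zeta$ are excluded. So we may take $\zeta$ of order $N$ so large that $\mu_N$ contains $\eta_0$, $\eta_1$ and all $x_v,y_v,x_\alpha,y_\alpha$. Put $\Delta=\mu_N\cup\Delta_0$. By Proposition \ref{pSeparated}, $(\Delta,\fL)$ is an equisingular arrangement over $R$. On its reduction to $k$ we choose the links
\[
(\id,\rho,\mu_N),\qquad(\id,L_\alpha,\{x_\alpha,y_\alpha\}),\qquad(L_\alpha,\varphi_\alpha L_\alpha,\sigma_\alpha).
\]

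Consider an element of $\fI(A)$. By the first link, $\rho_A^N$ fixes the liftings of all points of $\mu_N$, so $\rho_A^N=\id$. Hence the slope of $\rho_A$ is the root of unity $\zeta$, and $\rho_A$ has a unique fixed point. There is a unique coordinate in which this fixed point is $0$ and $1_A=1$. In this coordinate $\gamma_A=\gamma$ for all $\gamma\in\mu_N$.

The links of the second kind now say that $L_{\alpha,A}=L_\alpha$. The liftings of the points of $\Delta_0$ correspond, through the maps $g_v$, to liftings of the figures that fix $0$ and $1$. The links of the third kind determine the remaining lines and impose exactly the requirements. By (F1), $\fI=h_R$, and $(\Delta,\fL)$ is the universal arrangement.
\end{proof}

\section{A Kodaira fibration with prescribed deformation ring}\label{sSurface}

Apply Theorem \ref{tTower} to the arrangement of Theorem \ref{tArrangement}. We obtain a Kodaira fibration $f\colon S\to B$ with deformation ring $R$ and nowhere vanishing Kodaira--Spencer map. Moreover $K_S=\omega_S+f^*K_B$ is ample. This proves part (1) of Theorem \ref{tMain}, and part (3) except for the ampleness of $\Omega^1_S$. We next prove part (2). The degree of the cover may be divisible by $p$.

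\begin{theorem}\label{tEtale}
Every connected finite \'etale cover $S'\to S$ has deformation ring $R$.
\end{theorem}

\begin{proof}
\'Etale covers extend uniquely to deformations, which gives a map $h_R=\Def_S\to\Def_{S'}$.

Suppose first that $S'\to S$ is Galois. The Stein factorization $B'$ of $S'\to B$ is \'etale over $B$. Pull the tower back to $B'$, and add the \'etale Galois cover $S'\to S\times_BB'$ on top. The bundle $\omega_{S'}$ is ample, and the hypothesis of Lemma \ref{lFibration} holds by pull-back. The Kodaira--Spencer map of $S'\to B'$ vanishes nowhere, by Lemma \ref{lFranchis}(1) applied to the fibres.

The proof of Proposition \ref{pDescent} now applies to the longer tower. In Step 1, the Galois action of the top cover extends by Lemma \ref{lAut}. The extended action is free, so its quotient is a deformation of $S\times_BB'$, whatever the order of the group. In Step 4, an \'etale cover of a trivial deformation is trivial. We obtain a retraction $\Def_{S'}\to h_R$ that is injective on tangent spaces, and Lemma \ref{lRetract} applies.

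In general let $S''\to S$ be the Galois closure. We have just seen that the composite $\Def_S\to\Def_{S'}\to\Def_{S''}$ is an isomorphism. Since $H^0(T_{S''})=0$, we have $H^0(T_{S'})=0$, and the Hochschild--Serre sequence shows that $H^1(T_{S'})\to H^1(T_{S''})$ is injective. Lemma \ref{lRetract} applies again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cClass}]
Smooth projective surfaces with ample canonical bundle form an algebraic stack, locally of finite type over $\Z$. It is Deligne--Mumford near a surface without vector fields; see \cite{Art} and \cite[Section 1]{Vak}. So the deformation ring of such a surface is of the stated form, with $Z$ an \'etale chart. The converse is Theorem \ref{tMain}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cLift}]
(1) Such an algebra is a quotient of $W_n(k)[x_1,\dots,x_r]/(x_1,\dots,x_r)^n$ by finitely many equations. Their coefficients lie in $W_n(\F_q)$ for some $q$. So the algebra is obtained by base change from a finite local $W(\F_q)$-algebra $A_0$, and we take $Z=\Spec A_0$.

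(2) By Krasner's lemma, the extension is the compositum of $W(k)[1/p]$ with a number field $K$. We take $Z=\Spec\OO_K$.
\end{proof}

\begin{remark}
For $k=\C$, analytic germs with isomorphic completed local rings are isomorphic, by Artin approximation. So the Kuranishi space of $S$ is the germ of $Z(\C)$ at $o$, with its possibly non-reduced structure.
\end{remark}

\begin{remark}
By Lemma \ref{lFibration}, the deformations of $S$ are the same as those of the classifying map $B\to\mathcal M_g$, with $B$ allowed to vary. So every singularity of finite type over $\Z$ also occurs, without smooth parameters, on the space of unramified maps from complete smooth curves to the moduli stack of smooth curves. The genus $g$ produced by our construction depends on $R$ and is very large. We do not know whether one $g$ suffices for all $R$.
\end{remark}

\section{Ampleness of the cotangent bundle}\label{sAmple}

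The following completes the proof of Theorem \ref{tMain}. Over $\C$ it is due to Schneider \cite{Sch}; we give an argument that works in every characteristic.

\begin{proposition}
Let $f\colon S\to B$ be a Kodaira fibration with $\omega_S$ ample and nowhere vanishing Kodaira--Spencer map. Then $\Omega^1_S$ is ample.
\end{proposition}

\begin{proof}
Let $F$ be a fibre and let $h\colon F'\to F$ be a finite map of curves. We claim that $H^1(T_F)\to H^1(h^*T_F)$ is injective. The map $h$ is a separable map followed by a power of the Frobenius of $F$. Pull-back by Frobenius is injective on $H^1(T_F^m)$ for $m\ge1$, by \eqref{fFrob}. Pull-back by the separable map is injective by Lemma \ref{lFranchis}(1). This proves the claim. Consequently the extension
\[
0\to f^*K_B\to\Omega^1_S\to\omega_S\to0
\]
does not split on any such $F'$.

Let $\xi$ be the tautological class on the bundle $\P(\Omega^1_S)$ of rank one quotients, and let $\Sigma\cong S$ be the section given by $\omega_S$. Omitting pull-backs, we have $\xi=\Sigma+K_B$, and $\xi|_\Sigma=\omega_S$ is ample. In particular $\xi$ is nef.

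We check the Nakai--Moishezon criterion on an irreducible subvariety $V$ of dimension $d\ge1$. We may assume $V\not\subset\Sigma$. Then both terms on the right of
\[
\xi^d\cdot V=\xi^{d-1}\cdot\Sigma\cdot V+\xi^{d-1}\cdot K_B\cdot V
\]
are nonnegative, and the first is positive if $V$ meets $\Sigma$.

The complement of $\Sigma$ is the affine bundle of splittings of the extension above. By the claim, it contains no complete curve lying over a point of $B$. So if $V$ is disjoint from $\Sigma$, then $V$ is a curve dominating $B$, and the second term is positive.
\end{proof}

\end{document}
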